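\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.35in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CV}{\mathcal V}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\eps}{\epsilon}
\newcommand{\Ham}{\mathit{Ham}}
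\newcommand{\pt}{\mathit{pt}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\s}{\operatorname{c}}
\newcommand{\hn}{\scriptscriptstyle H}
\newcommand{\bgamma}{\bar{\gamma}}

\begin{document}

\title[Generic linear growth of the spectral norm]{Generic linear growth of
  the spectral norm on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D40, 37J11, 37E30}

\keywords{Spectral norm, Hofer norm, Hamiltonian diffeomorphisms, Floer
  homology, Power operations}


\begin{abstract}
  We prove that on a closed surface of positive genus the spectral norm, and
  hence the Hofer norm, of the iterates of a Hamiltonian diffeomorphism grows
  linearly for a $C^\infty$-open and dense set of maps. The proof rests on an
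  exact homogeneity property of the spectral invariants of degree one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

We prove that for a $C^\infty$-generic Hamiltonian diffeomorphism $\varphi$ of
a closed surface $\Sigma$ of positive genus the spectral norm
$\gamma(\varphi^k)$ grows linearly in $k$, and hence so does the Hofer norm.
The genericity condition is explicit and does not involve the iterates. It
suffices that the fixed points of $\varphi$ be non-degenerate and that the
contractible ones have distinct actions.

The problem of how the iterates of a Hamiltonian diffeomorphism move away from
the identity originates in \cite{Po}. The sequence $\gamma(\varphi^k)$ is
subadditive, and therefore has a slope
\[
  \bgamma(\varphi):=\lim_{k\to\infty}\frac{\gamma(\varphi^k)}{k}
  =\inf_{k\in\N}\frac{\gamma(\varphi^k)}{k}.
\]
Thus a single iterate bounds $\bgamma$ from above, while a lower bound is a
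statement about all iterates at once. A generic map has periodic orbits of
arbitrarily large period, and there is no evident way to tell which of them
determine $\gamma(\varphi^k)$.

For general maps, most of what is known concerns a weaker property than growth.
\c Cineli, Ginzburg and G\"urel showed in \cite{CGG} that on any closed
symplectic manifold $\liminf\gamma(\varphi^k)>0$ for a $C^\infty$-open and
dense set of maps, and that on $\Sigma$ this holds for all strongly
non-degenerate maps. Recently Alizadeh and Shelukhin, \cite{AS}, extended the
latter result to every Hamiltonian diffeomorphism of $\Sigma$ other than the
identity. Both theorems apply to some maps supported in a small disk, for which
the sequence $\gamma(\varphi^k)$ is bounded.

Growth has been established mainly in the presence of a large invariant set.
For autonomous flows on $\Sigma$ the slope was computed by Humili\`ere, Le Roux
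and Seyfaddini, \cite{HLS}, and the growth of the Hofer norm along such flows
is studied in \cite{PS, PR}. Maps with an essential invariant annulus are
treated in \cite{AS}. The question whether $\gamma(\varphi^k)$ must grow
linearly for a strongly non-degenerate map of $\Sigma$, or can stay bounded, is
raised in \cite[Rmk.\ 1.2]{CGG}. To the best of our knowledge, it was not known
even that this sequence is unbounded for a dense set of maps.

Our answer is given in terms of the spectral invariants $\s_a(\varphi)$ of the
classes $a\in\Ho_1(\Sigma)$. Let $\sigma(\varphi)$ be the difference between
the largest and the smallest of them. We show that
\begin{equation}
  \label{eq:intro}
  \gamma(\varphi^k)\geq k\,\sigma(\varphi)\quad\textrm{for all $k\in\N$}
\end{equation}
and for every $\varphi$. Since $\dim\Ho_1(\Sigma)\geq 2$, the number
$\sigma(\varphi)$ is positive unless several fixed points of $\varphi$ are
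degenerate or have equal action. Some condition on the actions is necessary:
there are strongly non-degenerate maps with $\gamma(\varphi^k)$ bounded; see
Proposition \ref{prop:bounded}.

Behind \eqref{eq:intro} is the identity
\begin{equation}
  \label{eq:intro2}
  \s_a(\varphi^p)=p\,\s_a(\varphi),\quad a\in\Ho_1(\Sigma;\F_p),
\end{equation}
valid for every prime $p$. In other words, however complicated the dynamics of
$\varphi$, orbits of period $p$ never improve on the fixed points in the
minimax problem for a class of degree one. This resembles the theorem of Morse
and Hedlund, \cite{Mo, He}, that on an orientable surface the iterates of a
closed geodesic minimizing in its free homotopy class are again minimizing, and
its counterpart for twist maps. In \eqref{eq:intro2}, however, there is no
convexity or twist assumption.

We obtain \eqref{eq:intro2} from an operation taking a Floer cycle of $\varphi$
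to a Floer cycle of $\varphi^p$. It is modeled on the top Dyer--Lashof
operation for double loop spaces, \cite{Co}, which is parametrized by a cycle
of dimension $p-1$ in the space of $p$-point configurations in the plane. In
singular cohomology this operation is, in degree one, a multiple of the
Steenrod operation $P^0=\mathit{id}$. Seidel used it in quantum cohomology,
\cite{Se23}, and configuration spaces are known to act on Floer complexes; see
\cite{AGV}. The closest relative of our construction is the equivariant
pair-of-pants product of Seidel, \cite{Se15}, and Shelukhin and Zhao,
\cite{SZ}, which also multiplies the action by $p$ but takes values in
equivariant Floer homology. The new observation is that the argument of a
polynomial turns a time-dependent Hamiltonian into a \emph{flat} connection on
the complement of its roots, canonically over the entire unordered
configuration space. As a result, our operation takes values in the ordinary
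Floer homology and loses no action.

The bound \eqref{eq:intro} also holds with $\varphi$ on the right-hand side
replaced by its lift $\hat\varphi$ to a finite covering of $\Sigma$. We expect
that this accounts for all of the growth.

\begin{Conjecture*}
  For every Hamiltonian diffeomorphism $\varphi$ of $\Sigma$, we have
  $\bgamma(\varphi)=\sup\sigma(\hat\varphi)$, where the supremum is taken over
  all finite connected coverings.
\end{Conjecture*}

We verify this over $\F_2$ for autonomous maps in Remark \ref{rmk:autonomous},
but in general we only prove the lower bound.

\begin{Remark}
  \label{rmk:scope}
  The operation is defined on symplectically aspherical manifolds of any
  dimension and gives lower bounds on $\bgamma$ there too. In contrast with
  \cite{CGG}, however, our genericity theorem is two-dimensional; see Remark
  \ref{rmk:higher}. The genus assumption cannot be dropped, because the
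  spectral norm is bounded on $S^2$, \cite{EP}. We do not know if the Hofer
  norm grows linearly for $C^\infty$-generic maps of $S^2$.
\end{Remark}

\section{Preliminaries and notation}
\label{sec:prelim}

This section collects the standard facts from Floer theory that we use. Their
proofs can be found in \cite{Sc, EP, PSS} and \cite[Chap.\ 12]{MS}.

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. We always
assume that $M$ is \emph{symplectically aspherical}, i.e., that $[\omega]$ and
$c_1(TM)$ vanish on $\pi_2(M)$. The letter $\Sigma$ is reserved for a surface
of genus $g\geq 1$. The ground field $\F$ is $\Q$ or $\F_p=\Z/p\Z$.

A Hamiltonian is a smooth function $H\colon S^1\times M\to\R$, where
$S^1=\R/\Z$. Its vector field is given by $i_{X_H}\omega=-dH_t$, and its
time-one map $\varphi_H$ is an element of the group $\Ham(M)$. We write
$H^{\natural k}$ for $H$ viewed as a $k$-periodic Hamiltonian, so that
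$H^{\natural k}$ generates $\varphi_H^k$. The map $\varphi_H$ is
\emph{non-degenerate} if $1$ is not an eigenvalue of its linearization at any
fixed point, and \emph{strongly non-degenerate} if all its iterates are
non-degenerate. The action of a contractible loop $x$ bounding a disk $D$ is
\[
  \CA_H(x)=\int_{S^1}H_t(x(t))\,dt-\int_D\omega .
\]

For a non-degenerate $H$, the Floer complex $\CF_*(H)$ is generated by the
contractible one-periodic orbits. Its differential counts solutions of
$\partial_su+J_t(\partial_tu-X_H)=0$, with the input at $s=-\infty$, and
decreases the action. The complex is obtained by extension of scalars from a
free complex of finite rank over $\Z$. We grade it by the Conley--Zehnder index
plus $n$, and identify its homology with $\Ho_*(M;\F)$ via the PSS isomorphism.
On a surface, the orbits of degree one are those of index zero, and they are
hyperbolic.

We will need the following description of this isomorphism. A closed cooriented
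hypersurface $N\subset M$ gives a cycle $x_N\in\CF_{2n-1}(H)$ representing
$[N]$. It counts solutions of the Floer equation in which the Hamiltonian is
switched off near $s=-\infty$ and $u(-\infty)\in N$. Dually, a loop $\Gamma$ in
$M$ gives a cocycle $\kappa_\Gamma\colon\CF_{2n-1}(H)\to\F$, which counts
solutions with the Hamiltonian switched off near $s=+\infty$ and
$u(+\infty)\in\Gamma$. On homology, $\kappa_\Gamma$ is the intersection number
with $\Gamma$.

The action of a chain is the largest action of an orbit entering it. For
$0\neq\alpha\in\Ho_*(M;\F)$, the \emph{spectral invariant} $\s_\alpha(H)$ is the
least action of a cycle representing $\alpha$. It is monotone and
$C^0$-continuous in $H$, and extends by continuity to all Hamiltonians. Adding
a constant to $H$ adds the same constant to $\s_\alpha(H)$. When each $H_t$ has
zero mean, $\s_\alpha(H)$ depends only on $\varphi=\varphi_H$, and we denote it
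by $\s_\alpha(\varphi)$. These invariants satisfy the triangle inequality
\begin{equation}
  \label{eq:triangle}
  \s_{\alpha\cap\beta}(\varphi\psi)\leq\s_\alpha(\varphi)+\s_\beta(\psi)
  \quad\textrm{when }\alpha\cap\beta\neq0,
\end{equation}
which implies that $\s_{[\pt]}\leq\s_\alpha\leq\s_{[M]}$, and the duality
relation
\begin{equation}
  \label{eq:duality}
  \s_\alpha(\varphi)=
  -\min\big\{\s_\beta(\varphi^{-1})\mid\alpha\cdot\beta\neq 0\big\}.
\end{equation}
Here $\alpha$ and $\beta$ have complementary degrees and $\alpha\cdot\beta$ is
the intersection number.

The \emph{spectral norm} is
\[
  \gamma(\varphi)=\s_{[M]}(\varphi)+\s_{[M]}(\varphi^{-1})
  =\s_{[M]}(\varphi)-\s_{[\pt]}(\varphi).
\]
It does not exceed the \emph{Hofer norm} $\|\varphi\|_{\hn}$, the infimum of
$\int(\max H_t-\min H_t)\,dt$ over all $H$ with $\varphi_H=\varphi$. It is also
$C^0$-continuous and extends continuously to the $C^0$-closure of $\Ham(M)$ in
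the group of homeomorphisms, \cite{Sey, BHS}.

Finally, for $\varphi\in\Ham(\Sigma)$ we set
\[
  \sigma(\varphi)=\max_a\s_a(\varphi)-\min_a\s_a(\varphi),
\]
where $a$ ranges through the non-zero classes in $\Ho_1(\Sigma;\F)$. Note that
$\s_a(\varphi)$ takes at most $2g$ values. Both $\gamma$ and $\sigma$ may
depend on $\F$, and we always take them over the same field.

\section{Main results}
\label{sec:results}

All of our lower bounds come from the following theorem, which compares
$\varphi$ and $\varphi^p$ in degree one and in codegree one.

\begin{Theorem}
  \label{thm:power}
  Let $p$ be a prime such that $\Ho_1(M;\Z)$ has no $p$-torsion, and let
  $\F=\F_p$. Then for every $\varphi\in\Ham(M)$ and all non-zero classes
  $a\in\Ho_1(M;\F)$ and $b\in\Ho_{2n-1}(M;\F)$, we have
  \[
    \s_a(\varphi^p)\geq p\,\s_a(\varphi)\quad\textrm{and}\quad
    \s_b(\varphi^p)\leq p\,\s_b(\varphi).
  \]
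  In particular, when $M$ is a surface, $\s_a(\varphi^p)=p\,\s_a(\varphi)$ for
  every prime $p$ and every non-zero $a\in\Ho_1(M;\F_p)$.
\end{Theorem}

By subadditivity, the information about one prime propagates to all iterates.
By letting the prime go to infinity, we also reach characteristic zero, which
is the setting of \cite{CGG}.

\begin{Theorem}
  \label{thm:slope}
  Let $\F=\Q$, or $\F=\F_p$ with $p$ as in Theorem \ref{thm:power}. Then for
  every $\varphi\in\Ham(M)$, every $k\in\N$ and all non-zero classes
  $a\in\Ho_1(M;\F)$ and $b\in\Ho_{2n-1}(M;\F)$, we have
  \begin{equation}
    \label{eq:slope}
    \s_{[M]}(\varphi^k)\geq k\,\s_a(\varphi)\quad\textrm{and}\quad
    \s_{[\pt]}(\varphi^k)\leq k\,\s_b(\varphi).
  \end{equation}
  In particular, when $M$ is a surface,
  $\gamma(\varphi^k)\geq k\,\sigma(\varphi)$.
\end{Theorem}

Neither theorem requires $\varphi$ to be non-degenerate.

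\begin{Example}
  Let $H=\sin(2\pi\theta_1)$ on $\T^2=\R^2/\Z^2$. The flow of $H$ has no
  non-constant contractible periodic orbits, so the spectral invariants of
  $\varphi_H^k$ are the usual minimax values of $kH$. Hence
  $\sigma(\varphi_H)=2$ and $\gamma(\varphi_H^k)=2k$. Thus the bound in Theorem
  \ref{thm:slope} is sharp.
\end{Example}

We are now in a position to state our main theorem. In it, $\F$ is $\Q$ or any
of the fields $\F_p$.

\begin{Theorem}
  \label{thm:generic}
  Let $\Sigma$ be a closed surface of genus $g\geq1$.
  \begin{itemize}
  \item[\rm{(i)}] Assume that $\varphi\in\Ham(\Sigma)$ is non-degenerate and
    that no $2g$ of its contractible fixed points of index zero have the same
    action. Then $\sigma(\varphi)>0$, and $\sigma(\varphi)$ is the difference
    of the actions of two such points.
  \item[\rm{(ii)}] The set $\CV=\{\sigma>0\}$ is $C^\infty$-dense in
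    $\Ham(\Sigma)$. It is open with respect to the spectral norm, and hence in
    the Hofer, $C^0$- and $C^\infty$-topologies. Every $\varphi\in\CV$ has a
    neighborhood in each of these topologies on which
    \[
      \gamma(\psi^k)\geq k\,\sigma(\varphi)/2\quad\textrm{for all $k\in\N$.}
    \]
  \end{itemize}
\end{Theorem}

The theorem has immediate consequences for Hofer's geometry and for
$C^0$-dynamics.

\begin{Corollary}
  \label{cor:hofer}
  For a $C^\infty$-open and dense set of $\varphi\in\Ham(\Sigma)$, the map
  $k\mapsto\varphi^k$ is a bi-Lipschitz embedding of $\Z$ into $\Ham(\Sigma)$
  equipped with the Hofer metric. Furthermore, $\gamma(\varphi^k)$ grows
  linearly for a $C^0$-open and dense set of Hamiltonian homeomorphisms of
  $\Sigma$.
\end{Corollary}

\begin{proof}
  The Hofer metric is bi-invariant, and for $\varphi\in\CV$ and $k\in\Z$ we
  have
  \[
    |k|\,\sigma(\varphi)\leq\gamma(\varphi^k)\leq\|\varphi^k\|_{\hn}\leq
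    |k|\,\|\varphi\|_{\hn}.
  \]
  This proves the first assertion. By \eqref{eq:lipschitz} below and the
  $C^0$-continuity of $\gamma$, the function $\sigma$ extends continuously to
  Hamiltonian homeomorphisms. The inequality
  $\gamma(\varphi^k)\geq k\sigma(\varphi)$ passes to the limit, and the open
  set where $\sigma>0$ contains the dense set $\CV$.
\end{proof}

The condition on the actions in Theorem \ref{thm:generic} cannot be replaced by
any amount of non-degeneracy. Together with the theorem, the next statement
answers the question from \cite[Rmk.\ 1.2]{CGG}.

\begin{Proposition}
  \label{prop:bounded}
  Every closed surface $\Sigma$ of positive genus admits a strongly
  non-degenerate Hamiltonian diffeomorphism $\varphi$ such that
  $\gamma(\varphi^k)\leq2\area(\Sigma)$ for all $k\in\N$.
\end{Proposition}

In Section \ref{sec:curves} we show that the linear growth in Theorem
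\ref{thm:generic} can already be seen on a single closed curve.

\section{Proofs and refinements}
\label{sec:proofs}

We construct the power operation and prove Theorem \ref{thm:power} in Section
\ref{sec:operation}. The remaining results stated above are derived in Section
\ref{sec:growth}. Section \ref{sec:curves} deals with curves and coverings.

\subsection{Proof of Theorem \ref{thm:power}}
\label{sec:operation}

In this subsection $\F=\F_p$. The reader who is content with the Hofer norm and
the spectral norm over $\F_2$ can set $p=2$ and ignore all signs.

Let $\Conf_p\subset\C^p$ be the space of ordered $p$-tuples of distinct points.
The symmetric group $\Sym_p$ acts on it freely. We identify the quotient with
the space $\PP$ of monic polynomials of degree $p$ with simple roots, by
sending $(z_1,\ldots,z_p)$ to $P(z)=\prod(z-z_i)$. Consider the closed
submanifold
\[
  V=\{\re z_1=\cdots=\re z_p\}\subset\Conf_p
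\]
of codimension $p-1$. Its normal bundle is the trivial bundle with fiber
$\R^p/\R(1,\ldots,1)$. Hence $V$ is cooriented, and a permutation multiplies
the coorientation by its sign. Denote by $\sgn$ the sign representation of
$\Sym_p$ over $\F$, and also the corresponding local system on $\PP$.

The following lemma is well known; see \cite{Fu, Va, BZ} and also \cite{Co}. We
recall the proof, since it is the only place where we use that $p$ is a prime.

\begin{Lemma}
  \label{lemma:cycle}
  There exists a smooth singular chain $Z\in C_{p-1}(\Conf_p;\F)$, with all
  simplices and their faces transverse to $V$, such that the image of $Z$ in
  $C_*(\Conf_p;\F)\otimes_{\Sym_p}\sgn$ is a cycle and $Z\cdot V\neq0$ in $\F$.
\end{Lemma}

\begin{proof}
  The complex in question computes $\Ho_*(\PP;\sgn)$, and intersection with $V$
  defines a class in $\Ho^{p-1}(\PP;\sgn)$. Since $\F$ is a field, it suffices
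  to show that this class is non-zero. By Poincar\'e duality on the complex
  manifold $\PP$, we need to check that $V/\Sym_p$ is not a boundary in the
  Borel--Moore homology with coefficients in $\sgn$.

  This homology is computed by the Fox--Neuwirth cell decomposition, \cite{FN,
    Fu}. The cell $e(p_1,\ldots,p_m)$ consists of the configurations lying on
  $m$ vertical lines, with $p_j$ points on the $j$th line from the left. It has
  dimension $p+m$. Labeling the points lexicographically trivializes $\sgn$
  over the cell. We orient the cell by the abscissas of the lines, followed by
  the ordinates of the points in this order.

  The only cell of dimension $p+1$ is $e(p)=V/\Sym_p$, and the cells of
  dimension $p+2$ are $e(j,p-j)$ with $0<j<p$. When the two lines merge, the
  boundary of $e(j,p-j)$ covers $e(p)$ once for each $(j,p-j)$-shuffle. A
  shuffle changes both the orientation and the trivialization of $\sgn$ by its
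  sign, and these two signs cancel. Therefore,
  \[
    \partial e(j,p-j)=\pm\binom{p}{j}\,e(p)=0
  \]
  over $\F_p$, and $e(p)$ is not a boundary.
\end{proof}

For instance, when $p=2$ we can take as $Z$ the half-turn $z_1=-z_2=e^{i\tau}$,
$\tau\in[0,\pi]$, which crosses $V$ once. From now on we fix a chain $Z$ as in
the lemma.

\begin{Proposition}
  \label{prop:operation}
  Assume that $H$ and $H^{\natural p}$ are non-degenerate, and let $\eps>0$.
  Then there exists a map $\xi$ from the cycles in $\CF_{2n-1}(H)$ to the
  cycles in $\CF_{2n-1}(H^{\natural p})$ with the following properties:
  \begin{itemize}
  \item[\rm{(a)}] $\CA_{H^{\natural p}}(\xi(x))\leq p\,\CA_H(x)+\eps$;
  \item[\rm{(b)}] if $x$ represents the reduction $b$ of an integral homology
    class, then $\xi(x)$ represents $\pm(Z\cdot V)\,b$.
  \end{itemize}
\end{Proposition}

\begin{proof}
  \emph{Step 1: The flat connection.} For $P\in\PP$, set
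  $S_P=\C\setminus P^{-1}(0)$ and define $s\colon S_P\to\R$ and
  $t\colon S_P\to\R/\Z$ by
  \[
    P=e^{2\pi(s+it)}.
  \]
  Since the roots of $P$ are simple, its critical values are non-zero. We only
  work over a neighborhood of the compact set swept by $Z$ in $\PP$. Thus we
  can fix $s_0$ so that $|s|<s_0$ at all critical points of all polynomials
  under consideration.

  The region $\{s\leq-s_0\}$ consists of $p$ punctured disks around the roots,
  and $(s,t)$ identifies each of them holomorphically with
  $(-\infty,-s_0]\times\R/\Z$. The region $\{s\geq s_0\}$ is a punctured
  neighborhood of infinity. There we use the branch of $P^{1/p}$ asymptotic to
  $z$, and the formula $P^{1/p}=e^{2\pi(s+it)/p}$ lifts $t$ to a function with
  values in $\R/p\Z$. This identifies the region with
  $[s_0,\infty)\times\R/p\Z$. Thus $S_P$ has $p$ input ends of period one and
  one output end of period $p$. The coordinates on all ends depend smoothly on
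  $P$ and involve no choices. In particular, they do not depend on the ordering
  of the roots, and the output end has no monodromy over $\PP$.

  Consider the one-form
  \[
    K_P=H_t\,dt+K'_P
  \]
  on $S_P$ with values in $C^\infty(M)$, where the perturbation $K'_P$ depends
  smoothly on $P\in\PP$ and is supported in $\{|s|\leq s_0\}$. Fix regular
  almost complex structures for $H$ and $H^{\natural p}$. Extend them from the
  ends to a family $J$ of compatible almost complex structures depending
  smoothly on $P\in\PP$ and $z\in S_P$. We study the maps $u\colon S_P\to M$
  satisfying
  \begin{equation}
    \label{eq:floer}
    \big(du-X_{K_P}(u)\big)^{0,1}_J=0.
  \end{equation}
  This is the Floer equation for $H$ on the input ends and for $H^{\natural p}$
  on the output end.

  Suppose that $u$ is asymptotic to contractible orbits $x_1,\ldots,x_p$ of $H$
  at the roots and to an orbit $y$ of $H^{\natural p}$ at infinity. Then $y$ is
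  contractible, since $S_P$ has genus zero. As $M$ is symplectically
  aspherical, the energy identity (see \cite[Sect.\ 8.1]{MS}) reads
  \begin{equation}
    \label{eq:energy}
    0\leq E(u)=\sum_{i=1}^p\CA_H(x_i)-\CA_{H^{\natural p}}(y)
    +\int_{S_P}\Omega_{K_P}(u),
  \end{equation}
  where $\Omega_K=dK+\frac12\{K,K\}$ is the curvature of $K$. For $K=H_t\,dt$,
  both terms in the curvature are multiples of $dt\wedge dt$ and so vanish
  everywhere on $S_P$. Hence, when $K'$ is sufficiently $C^1$-small, the last
  term in \eqref{eq:energy} is at most $\eps$ for all $P$ and $u$.

  \medskip\emph{Step 2: The operation.} Let $W\subset C_*(\Conf_p;\F)$ be the
  subcomplex spanned by the simplices of $Z$, their faces, and the images of
  these under $\Sym_p$. It is a finite complex of free $\F[\Sym_p]$-modules.

  For an $m$-simplex $\tau\colon\Delta^m\to\Conf_p$ of $W$, consider the pairs
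  $(q,u)$ with the following properties. The point $q$ lies in $\Delta^m$, and
  $u$ solves \eqref{eq:floer} for the polynomial with roots
  $\tau(q)=(z_1,\ldots,z_p)$. Moreover, $u$ is asymptotic to $x_i$ at $z_i$ and
  to $y$ at infinity. The space of such pairs has expected dimension
  \begin{equation}
    \label{eq:dim}
    m+\sum_{i=1}^p\deg x_i-2n(p-1)-\deg y.
  \end{equation}
  The variations of $K'_P$ at a given $P$ already span the cokernel of the
  linearization of \eqref{eq:floer}, by the usual unique continuation argument.
  Thus, by the Sard--Smale theorem, we can choose an arbitrarily small $K'$
  making these spaces regular for all simplices of $W$. Note that no
  equivariant transversality is needed, for the data are chosen on $\PP$ and
  $\Sym_p$ acts on $\Conf_p$ freely.

  The energy is bounded by \eqref{eq:energy}, there are no holomorphic spheres,
  and the domains vary in a compact family. Therefore, the spaces of dimension
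  zero are finite. The ends and boundary points of the spaces of dimension one
  correspond to Floer breaking and to the faces of $\tau$. Counting isolated
  solutions, we obtain a chain map
  \[
    W\otimes\CF_*(H)^{\otimes p}\to\CF_*(H^{\natural p}).
  \]
  We use the standard orientations, in which an orbit carries an orientation
  line whose parity is that of its degree; see \cite{Se08, SZ, AGV}. Relabeling
  the roots does not change the equation, and it changes the orientation by the
  Koszul sign. Hence the chain map descends to
  \[
    \Phi\colon W\otimes_{\Sym_p}\CF_*(H)^{\otimes p}\to\CF_*(H^{\natural p}).
  \]

  Let $x\in\CF_{2n-1}(H)$ be a cycle. Since $x$ has odd degree, $\Sym_p$ acts
  on $x^{\otimes p}$ by the sign. So, by the choice of $Z$, the chain
  $Z\otimes x^{\otimes p}$ is a cycle in the domain of $\Phi$. Set
  \[
    \xi(x)=\Phi\big(Z\otimes x^{\otimes p}\big).
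  \]
  By \eqref{eq:dim}, this cycle has degree $(p-1)+p(2n-1)-2n(p-1)=2n-1$.
  Property (a) follows from \eqref{eq:energy}.

  \medskip\emph{Step 3: The class of $\xi(x)$ depends only on the class of
    $x$.} Let $x'-x=\partial w$. Consider the abstract three-dimensional
  complex $U$ with basis $x,x',w$, graded as in $\CF_*(H)$, and with
  $\partial w=x'-x$. Let $U_0$ be a copy of $\F$ in degree $2n-1$. The map
  $U\to U_0$ sending $x$ and $x'$ to $1$ is a quasi-isomorphism, and hence so
  is the equivariant map $U^{\otimes p}\to U_0^{\otimes p}$. As $W$ is a finite
  complex of free modules,
  \[
    W\otimes_{\Sym_p}U^{\otimes p}\to W\otimes_{\Sym_p}U_0^{\otimes p}
  \]
  is a quasi-isomorphism too. The cycles $Z\otimes x^{\otimes p}$ and
  $Z\otimes(x')^{\otimes p}$ have the same image, and are therefore homologous.
  Applying the natural map $U\to\CF_*(H)$ and then $\Phi$, we see that $\xi(x)$
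  and $\xi(x')$ are homologous.

  \medskip\emph{Step 4: The class of $\xi(x)$.} Every class in
  $\Ho_{2n-1}(M;\Z)\cong\Ho^1(M;\Z)$ is represented by $N=\theta^{-1}(0)$ for a
  smooth map $\theta\colon M\to\R/\Z$ having $0$ as a regular value. By Step 3,
  we may assume that $x=x_N$. Since loops span $\Ho_1(M;\F)$, property (b)
  amounts to the identity
  \begin{equation}
    \label{eq:goal}
    \kappa_\Gamma\big(\xi(x_N)\big)=\pm(Z\cdot V)\,(N\cdot\Gamma)
  \end{equation}
  for every loop $\Gamma$ transverse to $N$, with a sign depending only on the
  orientation conventions.

  Glue the Floer data defining $x_N$ to each of the $p$ input ends of $S_P$,
  and the data defining $\kappa_\Gamma$ to the output end. In other words, we
  switch off the Hamiltonian outside the region $\{|s|\leq T\}$ for a large
  $T$. We obtain an equation on $\CP^1=S_P\cup\{z_1,\ldots,z_p,\infty\}$.
  Because we use the same data at all inputs, this equation depends only on
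  $P$. For a $(p-1)$-simplex $\tau$ of $W$, let $\nu_0(\tau)$ be the signed
  number of its solutions $(q,u)$ with
  \[
    \theta(u(z_i))=0\textrm{ for }i=1,\ldots,p,\quad\textrm{and}\quad
    u(\infty)\in\Gamma.
  \]
  By the standard gluing and compactness argument, as in \cite{PSS}, the
  left-hand side of \eqref{eq:goal} is equal to $\pm\nu_0(Z)$ once $T$ is large
  enough.

  Next, we deform this problem with a parameter $r\in[0,1]$. Fix a small
  $\delta>0$ and replace the conditions at the roots by
  \begin{equation}
    \label{eq:constraints}
    \theta(u(z_i))=r\delta\re z_i \pmod 1,\quad i=1,\ldots,p.
  \end{equation}
  Simultaneously, deform the equation through data depending only on $(r,P)$,
  so that at $r=1$ the Hamiltonian term vanishes and $J$ is constant. We take
  the deformation to be generic for $0<r<1$. The energy remains bounded and
  bubbling is impossible, so the spaces of solutions are compact.

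  Let $\nu_1(\tau)$ be the count of solutions at $r=1$. For a $(p-2)$-simplex
  $\tau'$, let $\mu(\tau')$ be the count of isolated solutions $(r,q,u)$ over
  $[0,1]\times\tau'$. The one-dimensional spaces of solutions over
  $[0,1]\times\tau$ show that
  \[
    \nu_1(\tau)-\nu_0(\tau)=\pm\mu(\partial\tau).
  \]
  Relabeling the roots permutes the $p$ real equations \eqref{eq:constraints}
  and changes nothing else. Thus it multiplies $\mu$ by the sign of the
  permutation, i.e., $\mu$ factors through $W\otimes_{\Sym_p}\sgn$. There
  $\partial Z=0$, and hence $\nu_0(Z)=\nu_1(Z)$.

  It remains to compute $\nu_1(Z)$. At $r=1$, the solutions are holomorphic
  spheres. They are constant because $M$ is symplectically aspherical, and
  constant spheres are regular. So we are counting the pairs
  $\big((z_1,\ldots,z_p),v\big)\in Z\times\Gamma$ with
  \[
    \theta(v)=\delta\re z_i\pmod 1,\quad i=1,\ldots,p.
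  \]
  When $\delta$ is small, these equations say that $(z_1,\ldots,z_p)\in V$ and
  that $v$ lies on the level $\theta=\delta\re z_1$, which is close to $N$. The
  linearization of the equations is block triangular with respect to the
  subspace $\R(1,\ldots,1)\subset\R^p$. Up to non-zero constant factors, its
  diagonal blocks are the linearizations of the intersection of $Z$ with $V$
  and of $\Gamma$ with this level. Both intersections are transverse, and we
  conclude that $\nu_1(Z)=\pm(Z\cdot V)(N\cdot\Gamma)$. This proves
  \eqref{eq:goal} and the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
  Since $\Ho_1(M;\Z)$ has no $p$-torsion, every class
  $b\in\Ho_{2n-1}(M;\F_p)\cong\Ho^1(M;\F_p)$ is the reduction of an integral
  class. By continuity of spectral invariants, we may assume that
  $\varphi=\varphi_H$, where $H$ has zero mean and both $H$ and
  $H^{\natural p}$ are non-degenerate. Let $x$ be a cycle representing $b$ with
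  action $\s_b(\varphi)$. By Proposition \ref{prop:operation} and Lemma
  \ref{lemma:cycle}, the cycle $\xi(x)$ represents a non-zero multiple of $b$
  and has action at most $p\,\s_b(\varphi)+\eps$. As $\eps>0$ is arbitrary,
  \[
    \s_b(\varphi^p)\leq p\,\s_b(\varphi).
  \]
  Applying this to $\varphi^{-1}$ and using \eqref{eq:duality} twice, we get
  \[
    \s_a(\varphi^p)=-\min_{a\cdot b\neq0}\s_b(\varphi^{-p})
    \geq-p\min_{a\cdot b\neq0}\s_b(\varphi^{-1})=p\,\s_a(\varphi).
  \]
  On a surface, $\Ho_1(M;\Z)$ is torsion-free and $2n-1=1$, so both
  inequalities apply to the same class.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:slope} and \ref{thm:generic} and of
  Proposition \ref{prop:bounded}}
\label{sec:growth}

We will use the following observation. Let $\lambda_k$ be a subadditive
sequence such that $\lambda_{p^r}\geq p^rA$ for all $r\in\N$. Then
\begin{equation}
  \label{eq:fekete}
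  \lambda_k\geq kA\quad\textrm{for all $k\in\N$,}
\end{equation}
because $\inf\lambda_k/k=\lim\lambda_k/k\geq A$.

\begin{proof}[Proof of Theorem \ref{thm:slope}]
  Assume first that $\F=\F_p$. Applying Theorem \ref{thm:power} $r$ times, we
  obtain
  \[
    \s_{[M]}\big(\varphi^{p^r}\big)\geq\s_a\big(\varphi^{p^r}\big)
    \geq p^r\s_a(\varphi)
    \quad\textrm{and}\quad
    \s_{[\pt]}\big(\varphi^{p^r}\big)\leq\s_b\big(\varphi^{p^r}\big)
    \leq p^r\s_b(\varphi).
  \]
  By \eqref{eq:triangle}, the sequences $\s_{[M]}(\varphi^k)$ and
  $-\s_{[\pt]}(\varphi^k)=\s_{[M]}(\varphi^{-k})$ are subadditive. Now
  \eqref{eq:slope} follows from \eqref{eq:fekete}.

  Next, let $\F=\Q$ and fix $k$. We may assume that $a$ and $b$ are integral
  and, by continuity, that $\varphi$ and $\varphi^k$ are non-degenerate.

  Consider a non-degenerate Hamiltonian $G$ and an integral cycle
  $x\in\CF_*(G)$ representing a non-torsion class $\alpha$. Over any field,
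  $\s_\alpha(G)\leq A$ if and only if $x$ becomes a boundary in the quotient of
  $\CF_*(G)$ by the subcomplex of chains with action at most $A$. This
  condition is the equality of the ranks of two integer matrices, and only
  finitely many matrices arise as $A$ varies. The rank of an integer matrix
  over $\F_p$ is equal to its rank over $\Q$ when $p$ is large. Hence, for all
  large $p$, the reduction of $\alpha$ is non-zero and has the same spectral
  invariant over $\F_p$ as $\alpha$ has over $\Q$.

  Take $p$ so large that this applies to the four spectral invariants in
  \eqref{eq:slope} and that $\Ho_1(M;\Z)$ has no $p$-torsion. Then
  \eqref{eq:slope} over $\Q$ follows from \eqref{eq:slope} over $\F_p$.

  Finally, when $M$ is a surface, choose $a$ with the largest and $b$ with the
  smallest spectral invariant in degree one, and subtract the second inequality
  in \eqref{eq:slope} from the first.
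\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
  Let $\varphi=\varphi_H$ be non-degenerate. Each $\s_a(\varphi)$ with
  $a\in\Ho_1(\Sigma;\F)$ is the action of an orbit of index zero. Thus
  $\sigma(\varphi)$ is the difference of two such actions.

  Suppose that $\sigma(\varphi)=0$, i.e., that all $\s_a(\varphi)$ are equal to
  the same number $A$. Let $Y$ be the space of cycles of degree one with action
  at most $A$. Then $Y$ surjects onto $\Ho_1(\Sigma;\F)$. Project $Y$ to the
  span of the orbits of degree one with action exactly $A$. The kernel consists
  of cycles with action less than $A$, and these are trivial in homology.
  Therefore, the image has dimension at least $2g$, and there are at least $2g$
  orbits of index zero with action $A$. This proves Part (i).

  Let us show that $\CV$ is $C^\infty$-dense. Non-degenerate maps are dense, so
  let $H$ be non-degenerate, with contractible one-periodic orbits
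  $x_1,\ldots,x_m$. The graphs of these orbits in $S^1\times\Sigma$ are
  disjoint. Pick functions $\chi_i$ equal to $1$ near the graph of $x_i$ and to
  $0$ near the other graphs. When the numbers $\eps_i$ are small, the
  Hamiltonian $H+\sum\eps_i\chi_i$ is non-degenerate and has the same
  contractible one-periodic orbits as $H$. The action of $x_i$ changes by
  $\eps_i$. Hence, for almost all small $\eps_i$, the actions are pairwise
  distinct. Since $2g\geq2$, Part (i) shows that the perturbed map is in $\CV$.

  To prove that $\CV$ is open, note that by \eqref{eq:triangle} we have
  \[
    \s_a(\psi)\leq\s_a(\varphi)+\s_{[\Sigma]}(\varphi^{-1}\psi)
    \quad\textrm{and}\quad
    \s_{a'}(\varphi)\leq\s_{a'}(\psi)+\s_{[\Sigma]}(\psi^{-1}\varphi)
  \]
  for any two non-zero classes $a$ and $a'$. Adding these inequalities and then
  exchanging the roles of $\varphi$ and $\psi$, we see that
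  \begin{equation}
    \label{eq:lipschitz}
    |\sigma(\varphi)-\sigma(\psi)|\leq\gamma(\varphi^{-1}\psi).
  \end{equation}
  So, for $\varphi\in\CV$, we have $\sigma(\psi)>\sigma(\varphi)/2$ whenever
  $\gamma(\varphi^{-1}\psi)<\sigma(\varphi)/2$. This condition defines a
  neighborhood of $\varphi$ in all the topologies in question, and Theorem
  \ref{thm:slope} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
  Let $F$ be a Morse function on $\Sigma$ with one maximum, one minimum and
  $2g$ saddles, all saddles lying on the level $X=F^{-1}(0)$. Then $X$ is a
  connected graph whose vertices are the saddles, and its complement consists
  of two open disks $D_\pm$.

  Consider the Hamiltonians $H=F+G$, where $G$ belongs to the Fr\'echet space
  of functions vanishing to infinite order along $S^1\times X$. The graph $X$
  is invariant under the flow of $H$. The only periodic points on $X$ are the
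  saddles, and they are hyperbolic. The standard proof that periodic points are
  generically non-degenerate (see \cite{Ro}) uses only perturbations supported
  near periodic orbits, and so it applies in the invariant open set
  $\Sigma\setminus X$. Thus $\varphi=\varphi_H$ is strongly non-degenerate for
  $G$ in a residual set.

  The maps $\varphi^k$ and $\varphi^{-k}$ are generated by the Hamiltonians
  $kH_{kt}$ and $-kH_{-kt}$, which vanish on $X$. Hence it suffices to show
  that $\s_{[\Sigma]}(K)\leq\area(\Sigma)$ for every Hamiltonian $K$ vanishing
  on $X$. For any $\eps>0$, we have $K\leq K_++K_-+\eps$, where $K_\pm$ are
  autonomous and supported in $D_\pm$. By the energy--capacity inequality from
  \cite{HLS}, the invariant $\s_{[\Sigma]}$ of a Hamiltonian supported in a
  disk is at most the area of the disk. By monotonicity and the triangle
  inequality,
  \[
    \s_{[\Sigma]}(K)\leq\area(D_+)+\area(D_-)+\eps=\area(\Sigma)+\eps.
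    \qedhere
  \]
\end{proof}

\subsection{Curves, coverings and further remarks}
\label{sec:curves}

For two Hamiltonian isotopic simple closed curves in $\Sigma$, set
\[
  d_{\hn}(L,L')=\inf\big\{\|\psi\|_{\hn}\mid\psi(L)=L'\big\}.
\]
Clearly, $d_{\hn}(L,\varphi^k(L))\leq\|\varphi^k\|_{\hn}$. The next result is
therefore a refinement of the first assertion of Corollary \ref{cor:hofer}.

\begin{Proposition}
  \label{prop:curves}
  Let $\F=\F_2$. For every $\varphi\in\Ham(\Sigma)$, there exists a non-zero
  class in $\Ho_1(\Sigma;\F_2)$ such that for all simple closed curves $L$ in
  this class and all $k\in\N$,
  \[
    d_{\hn}\big(L,\varphi^k(L)\big)\geq k\,\sigma(\varphi).
  \]
\end{Proposition}

Recall that every non-zero class in $\Ho_1(\Sigma;\F_2)$ is represented by a
simple closed curve.

\begin{proof}
  For a non-separating curve $L$, let $\ell_+$ and $\ell_-$ be the Lagrangian
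  spectral invariants of the classes $[L]$ and $[\pt]$, normalized by using
  Hamiltonians with zero mean. They have the following properties; see
  \cite{Le, LZ, KS}:
  \begin{itemize}
  \item $\ell_+(\varphi\psi)\leq\ell_+(\varphi)+\ell_+(\psi)$ and
    $\ell_-(\varphi)=-\ell_+(\varphi^{-1})$;
  \item $\ell_+(\varphi)-\ell_-(\varphi)\leq d_{\hn}(L,\varphi(L))$;
  \item $\ell_-(\varphi)\leq\s_b(\varphi)$ whenever $b\cdot[L]\neq0$.
  \end{itemize}
  The last property comes from the action of the Hamiltonian Floer homology on
  the Lagrangian Floer homology. Applying it to $\varphi^{-1}$ and using
  \eqref{eq:duality}, we also have
  \begin{equation}
    \label{eq:lagrangian}
    \ell_+(\varphi)\geq\s_{[L]}(\varphi).
  \end{equation}
  Thus Theorem \ref{thm:power} with $p=2$ and \eqref{eq:fekete} yield
  \[
    \ell_+(\varphi^k)\geq k\,\s_{[L]}(\varphi)\quad\textrm{and}\quad
    \ell_-(\varphi^k)\leq k\,\s_b(\varphi)\textrm{ when }b\cdot[L]\neq0.
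  \]

  Now pick $b$ with the smallest spectral invariant. The classes $a$ with
  $a\cdot b=0$ form a proper subspace of $\Ho_1(\Sigma;\F_2)$. So do the
  classes whose spectral invariant is not the largest, together with zero. A
  vector space is never a union of two proper subspaces, and any class outside
  both has the required property.
\end{proof}

The invariant $\sigma$ does not see growth concentrated along separating
curves. For example, it vanishes for a bump function on an essential separating
annulus. This is remedied by passing to a covering.

\begin{Proposition}
  \label{prop:covering}
  Let $\hat\Sigma\to\Sigma$ be a finite connected covering, and let
  $\hat\varphi$ be generated by the pull-back $\hat H$ of a Hamiltonian $H$
  generating $\varphi$. Then $\gamma(\varphi^k)\geq k\,\sigma(\hat\varphi)$ for
  all $k\in\N$.
\end{Proposition}

\begin{proof}
  For a non-degenerate $H$, equip $\hat\Sigma$ with the pulled-back almost
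  complex structure and send each contractible orbit to the sum of its lifts.
  This is an action-preserving chain map $\CF_*(H)\to\CF_*(\hat H)$. It induces
  the transfer on homology, and so takes $[\Sigma]$ to $[\hat\Sigma]$. Hence
  $\s_{[\hat\Sigma]}(\hat H)\leq\s_{[\Sigma]}(H)$, and by continuity this holds
  for all $H$. Therefore, $\gamma(\hat\varphi^k)\leq\gamma(\varphi^k)$, and it
  remains to apply Theorem \ref{thm:slope} to $\hat\varphi$.
\end{proof}

\begin{Remark}
  \label{rmk:autonomous}
  Let us check the Conjecture for an autonomous Hamiltonian $H$ with zero mean
  and $\F=\F_2$. By \cite{HLS}, we have $\bgamma(\varphi_H)=h_+-h_-$. Here
  $h_+$ is the supremum of $h$ such that $\{H>h\}$ contains a non-contractible
  loop, and $h_-$ is the infimum of $h$ such that $\{H<h\}$ contains one. Given
  $\eps>0$, pick non-contractible simple closed curves on which $H>h_+-\eps$
  and $H<h_-+\eps$, respectively. In a suitable finite covering they have
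  non-separating lifts $L_+$ and $L_-$. The Lagrangian spectral invariants lie
  between the minimum and the maximum of the Hamiltonian on the curve. So, by
  \eqref{eq:lagrangian} and the property preceding it,
  \[
    \s_{[L_-]}(\hat\varphi_H)<h_-+\eps\quad\textrm{and}\quad
    \s_b(\hat\varphi_H)>h_+-\eps\textrm{ when }b\cdot[L_+]\neq0.
  \]
  Thus $\sigma(\hat\varphi_H)>\bgamma(\varphi_H)-2\eps$, and the opposite bound
  is Proposition \ref{prop:covering}.
\end{Remark}

\begin{Remark}
  \label{rmk:higher}
  In any dimension, Theorem \ref{thm:slope} shows that $\gamma(\varphi^k)$
  grows linearly as soon as $\s_a(\varphi)>\s_b(\varphi)$ for some
  $a\in\Ho_1(M)$ and $b\in\Ho_{2n-1}(M)$. This is an open condition, but it is
  not dense when $n>1$. Indeed, for a small multiple $\eps F$ of a
  self-indexing Morse function, all the invariants $\s_a$ are equal to $\eps$
  and all the invariants $\s_b$ to $(2n-1)\eps$. We do not know if linear
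  growth, or even unboundedness, of the sequence $\gamma(\varphi^k)$ is
  $C^\infty$-generic on symplectically aspherical manifolds of dimension
  greater than two.
\end{Remark}

\end{document}
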